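\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{fact}[tm]{Fact}
\newtheorem{defi}[tm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{sp}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bL}{\mathbf L}
\newcommand{\YY}{\mathbb Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\kb}{\bar k}

\title{Linnik's problem over function fields via singular Hitchin fibers}
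\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over the function field of a curve with a fixed large constant field of odd order, we count the $n\times n$ matrices of bounded height with a given characteristic polynomial. The asymptotic formula has a power saving and is uniform over all separable, geometrically irreducible polynomials. We also prove that torus packets of arbitrary orders in geometrically primitive extensions equidistribute with a power saving.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Linnik's problem \cite{Li} asks how the integral $n\times n$ matrices with a given characteristic polynomial are distributed when the polynomial grows. The conjugacy classes of these matrices are the ideal classes of an order. The problem is therefore closely tied to the equidistribution of packets of torus orbits in the space of lattices. Over $\mathbb Q$ the quadratic case is Duke's theorem \cite{Du}, and totally real cubic fields were treated by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}. The recent preprints \cite{OA1,OA2} prove weak convergence for orders in totally real fields of prime degree and in primitive totally real quartic fields. There are results in every degree when the polynomial is fixed \cite{EMS} or the field is fixed \cite{BO}. For bounds that are uniform in the polynomial, see \cite{HOS,BGS}. Over function fields, the equidistribution theorems of \cite{ST,Saw,Sae} concern quadratic extensions.

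We solve Linnik's problem over function fields in every degree, for a fixed constant field $k=\mathbb F_q$ with $q$ odd and large in terms of $n$. The error term saves a power. We assume no splitting condition and no condition on subfields, and the discriminant need not be squarefree.

Let $D$ be a smooth projective geometrically connected curve over $k$, of genus $\gamma$, with function field $F$ and zeta function $\zeta$. Let $\cL$ be a line bundle of degree $\ell$ on $D$, and let
\[
a=T^n+a_1T^{n-1}+\dots+a_n,\qquad a_i\in H^0(D,\cL^i),
\]
be separable and irreducible over $\kb F$. The spectral curve $C_a=\{a=0\}$ lies in the total space of $\cL$ and has arithmetic genus
\[
g=1+n(\gamma-1)+n(n-1)\ell/2.
\]
Its compactified Jacobian $\overline J_a$ is the Hitchin fiber over $a$. For an effective divisor $N$, a \emph{bundle of level $N$} is a pair $z=(E,\alpha)$, where $E$ is a vector bundle of rank $n$ and $\alpha:E|_N\simeq\cO_N^n$ is a framing. Fix $\theta_0\in M_n(\cL|_N)$ and put
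\[
r_a(z)=\#\{\theta\in H^0(\End E\otimes\cL):\ \det(T-\theta)=a,\ \ \alpha\theta|_N\alpha^{-1}=\theta_0\}.
\]
We write $\spr E=\mu_{\max}(E)-\mu_{\min}(E)$.

\begin{thmA}
For each $n\ge2$ there are constants $B,q_0$ with the following properties. Let $q\ge q_0$ be odd, and let $D,\cL,a,N,\theta_0$ be as above.
\begin{enumerate}
\item Let $z=(E,\alpha)$ and $z'=(E',\alpha')$ have isomorphic framed determinants. If $\ell\ge B(1+\gamma+\deg N+\spr E+\spr E')$, then
\[
|r_a(z)-r_a(z')|\le q^{\,g-\ell/B}.
\]
\item Let $N=0$, and assume that $k(C_a)$ contains no nontrivial unramified cyclic extension of $F$. If $\ell\ge B(1+\gamma+\spr E)$, then
\[
r_a(E)=\frac{(1+\epsilon)\,\#\overline J_a(k)}{\#\Pic^0(D)(k)\;q^{(n^2-1)(\gamma-1)}\,\zeta(2)\cdots\zeta(n)},\qquad |\epsilon|\le q^{-\ell/B}.
\]
\end{enumerate}
\end{thmA}

For $D=\PP^1$ the assumption on cyclic extensions is automatic. So, for every separable absolutely irreducible $a$ with $\deg a_i\le i\ell$, the number of matrices over $\mathbb F_q[t]$ with entries of degree at most $\ell$ and characteristic polynomial $a$ is
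\[
q^{n^2-1}\prod_{i=2}^n(1-q^{-i})(1-q^{1-i})\cdot\#\overline J_a(\mathbb F_q)\cdot\bigl(1+O(q^{-\ell/B})\bigr)\qquad(\ell\ge B).
\]
Part (1) gives the distribution of these matrices in congruence classes and, for $N$ supported at infinity, in small balls.

The proof compares two counts without computing either. Let $x$ be a point of $D$ over which $C_a$ is \'etale. A matrix $\theta$ determines an invariant hyperplane in $E|_x$, and we show that all hyperplanes occur about equally often. Over a finite field, the generalized Jacobian with modulus over $x$ contains an abelian variety of small codimension. This allows us to move the hyperplane along a line $\PP^1$ while the spectral data range over a fixed \emph{proper} variety. The action of the Picard group confines the vanishing cycles to a locus of large codimension. Hence the cohomology in the top degrees is constant along the line, and it cancels in the comparison. It follows that the counting measure is almost invariant under a Hecke operator, and the spectral gap concludes the proof.

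The argument needs only two properties of the Hitchin fiber, which we isolate in Definition \ref{regular}. They also hold for the closure of a single Picard orbit on a curve with arbitrary, possibly non-planar, singularities, provided the cover is primitive. This gives a second theorem.

Let $\mathbb A$ be the adeles of $F$, and let $\mu$ be the invariant probability measure on $[\mathrm{PGL}_n]=\mathrm{PGL}_n(F)\backslash\mathrm{PGL}_n(\mathbb A)$. A separable subfield $K\subset M_n(F)$ of degree $n$ defines a torus $\mathbf T\subset \mathrm{PGL}_n$. For $\mathbf g\in\mathrm{GL}_n(\mathbb A)$, the \emph{homogeneous toral set} $\mathbf T(F)\backslash\mathbf T(\mathbb A)\mathbf g$ carries a natural probability measure $\mu_{K,\mathbf g}$. The local orders $K_v\cap\mathbf g_vM_n(\cO_v)\mathbf g_v^{-1}$ form a sheaf of orders $\cB$ on $D$. Its genus is $g=1-\chi(\cB)$, and its discriminant has degree $2g-2-n(2\gamma-2)$.

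\begin{thmB}
For each $n\ge2$ there are constants $B,q_0$ with the following property. Let $q\ge q_0$ be odd. Assume that $K\otimes_k\kb$ is a field and has no subfield strictly between $\kb F$ and itself. Let $f$ be a bounded function on $[\mathrm{PGL}_n]$, invariant under the principal congruence subgroup of level $N$. If $K/F$ is cyclic with conductor at most $N$, assume also that $f$ is orthogonal to the nontrivial characters $\chi\circ\det$. Then, for every $\mathbf g$ with $g\ge B(1+\gamma+\deg N)$,
\[
|\mu_{K,\mathbf g}(f)-\mu(f)|\le q^{-g/B}\|f\|_\infty .
\]
\end{thmB}

For $n$ prime, the condition on $K$ only excludes the constant field extension. The estimate is uniform in the field and in the order, whatever the relative sizes of the field discriminant and the conductor. We have not made $B$ and $q_0$ explicit. The method gives nothing for small $q$ or over number fields.

Several ideas come from earlier work. Shende and Tsimerman \cite{ST} introduced the strategy of matching cohomology in high degrees and bounding the remaining Betti numbers exponentially in the genus. They used the Lefschetz hyperplane theorem on hyperelliptic Jacobians. The use of the Picard action on a singular Hitchin fiber, together with a codimension bound for large stabilizers, is due to Ng\^o \cite{Ng}; our regularity condition is modeled on his $\delta$-regularity. For the control of vanishing cycles by transversality, compare \cite{MS}. The interplay between the class group action and Hecke operators goes back to Linnik.

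\section{Notation and preliminaries}

\subsection{General notation and facts}

Throughout, $q$ is odd and $q\geq 5$. We write $k_r=\mathbb F_{q^r}$. Unless we say otherwise, implied constants depend only on $n$. We use repeatedly that $D$ has a line bundle of degree one over $k$.

For vector bundles $V,W$ on $D$ we have $h^0(V)\le\operatorname{rk}V\cdot\max(0,\mu_{\max}(V)+1)$, and $V$ is globally generated if $\mu_{\min}(V)\ge2\gamma$. The latter gives
\[
\mu_{\min}(V\otimes W)\ge\mu_{\min}(V)+\mu_{\min}(W)-2\gamma-1.
\]
For $t\ge\gamma+1$, we say that a bundle is \emph{$t$-bounded} if its rank is $O(1)$ and all its Harder--Narasimhan slopes are $O(t)$.

\begin{fact}[Bounded bundles]\label{bounded} Let $t\geq\gamma+1$.
\begin{enumerate}
\item Duals, tensor products, kernels of morphisms, and quotients by $t$-bounded subbundles of $t$-bounded bundles are $t$-bounded. If $E$ has rank $n$ and $\spr E\le t$, then $\End E$ is $t$-bounded.
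\item The bundles of rank $n$ and given degree with $\spr E\le t$ all occur in a family of dimension $O(t)$. Over $k$ there are at most $q^{O(t)}$ of them.
\end{enumerate}
\end{fact}

\begin{proof}
(1) For a kernel, $\mu_{\max}$ is bounded above by that of the source. The degree is bounded below because the degree of the image is bounded above. Quotients are dual to this, and the rest follows from the displayed inequality.

(2) Twist so that $2\gamma\le\mu_{\min}(E^\vee)<2\gamma+1$. Then $n$ sections of $E^\vee$ embed $E$ in $\cO_D^n$ with colength $m=O(t)$. The Quot scheme of such subsheaves has dimension $nm$. Its number of points is the coefficient of $u^m$ in $\prod_{i=0}^{n-1}Z_D(q^iu)$, where $Z_D(q^{-s})=\zeta(s)$.
\end{proof}

\subsection{Test functions and Hecke operators}

A \emph{test function of level $N$} is a bounded function on $[\mathrm{PGL}_n]$ that is invariant under the principal congruence subgroup of level $N$. Equivalently, it is a bounded function on bundles of level $N$ that is invariant under twisting by framed line bundles.

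The symbol $\sum_z$ denotes a sum over the isomorphism classes of bundles of level $N$ over $k$ with $0\le\deg E<n$. We have
\begin{equation}\label{haar}
\mu(f)=\frac1{m_N}\sum_z\frac{f(z)}{\#\Aut z},
\end{equation}
where, by Siegel's formula \cite{HN},
\[
m_N=\frac{n\,\#\mathrm{GL}_n(\cO_N)\,\#\Pic^0(D)(k)}{q-1}\;q^{(n^2-1)(\gamma-1)}\zeta(2)\cdots\zeta(n)\le q^{O(1+\gamma+\deg N)}.
\]

Let $L^2_0$ be the orthogonal complement of the functions $\chi\circ\det$, where $\chi$ ranges over the idele class characters with $\chi^n=1$. A test function of level $N$ decomposes as $f=f_0+f_1$, where $f_0\in L^2_0$ and $f_1$ is a finite combination of functions $\chi\circ\det$ with $\chi$ of conductor at most $N$. Since $f_1$ is the average of $f$ along the fibers of the determinant, $\|f_0\|_\infty\le2\|f\|_\infty$.

Let $x$ be a closed point outside $N$. For a hyperplane $\lambda\subset E|_x$, let $z_\lambda$ be the preimage of $\lambda$ in $E$, with the induced framing. Let $\mathsf Tf(z)$ be the average of $f(z_\lambda)$ over all $\lambda$.

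\begin{fact}[Spectral gap]\label{gap}
The norm of $\mathsf T$ on the functions of level $N$ in $L^2_0$ is at most $n\,q^{-\deg x/2}$.
\end{fact}

Indeed, by strong approximation $L^2_0$ has no nonzero $\mathrm{SL}_n(F_x)$-invariant vector. For $n\ge3$ the assertion then follows from Oh's bound for matrix coefficients \cite[Theorem 1.1]{Oh}. For $n=2$ it follows from the temperedness of $L^2_0$ at $x$, whose cuspidal case is Drinfeld's theorem \cite{Dr}.

\subsection{Counting points}

Let $b(V)$ be the sum of the compactly supported $l$-adic Betti numbers of a $k$-scheme $V$ of finite type, where $l\nmid q$.

\begin{fact}\label{betti}\
\begin{enumerate}
\item If $V\subset\mathbb A^m$ is defined by $m'$ equations of degree at most $d$, then $b(V)\le3(d+2)^{m+m'}$.
\item If $q^{-rw}(\#V(k_r)-\#V'(k_r))$ is bounded as $r\to\infty$, then
\[
|\#V(k)-\#V'(k)|\le(b(V)+b(V'))\,q^w .
\]
\item A smooth connected commutative $k$-group of dimension $d$ has at least $(q/4)^d$ rational points. A smooth projective geometrically connected curve of genus $g$ has at most $2\cdot4^gq^d$ effective divisors of degree $d$.
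\end{enumerate}
\end{fact}

\begin{proof}
Part (1) is due to Katz \cite[Theorem 12]{Ka}, and (3) follows from Weil's bounds. For (2), the trace formula writes the difference as $\sum m_i\alpha_i^r$, with distinct $\alpha_i$, nonzero integers $m_i$, and $\sum|m_i|\le b(V)+b(V')$. The function $\sum m_i/(1-\alpha_iu)$ has no pole in $|u|<q^{-w}$. Hence $|\alpha_i|\le q^w$ for all $i$.
\end{proof}

\section{Hitchin fibers and toral sets as families of lattices}

In this section we put the two counting problems in a common form, and we verify the two properties used in the rest of the paper.

\subsection{Families of lattices}\label{families}

Let $\pi:C\to D$ be a separable cover of degree $n$, with $C$ smooth, projective and geometrically connected. Let $g_C$ be its genus, $K$ its function field and $J$ its Jacobian. Put $\cA=\pi_*\cO_C$.

Fix effective divisors $\ff$ and $N$ on $D$. A \emph{lattice} is an $\cO_D$-module $\Lambda$ with $\cA(-\ff)\subset\Lambda\subset\cA$. Lattices form a projective scheme $\mathrm{Gr}$. Let $\mathrm{Gr}_N\to\mathrm{Gr}$ parametrize lattices with a framing along $N$. The smooth connected group
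\[
R=(\cA/\cA(-\ff-N))^\times
\]
acts on both schemes.

A \emph{family of size $g$} consists of these data, a nonempty closed $R$-stable subvariety $S\subset\mathrm{Gr}$, and a locally closed $R$-stable subvariety $\Sigma\subset\mathrm{Gr}_N$ lying over $S$. We require that $\cA\Lambda=\cA$ on $\Sigma$, and that
\[
g_C+\dim S\le g,\qquad\deg\ff\le g,\qquad1+\gamma+\deg N\le g.
\]

An \emph{auxiliary point} is a closed point $y\in C$, with image $x\in D$, such that $k(y)=k(x)$, the point $x$ lies outside $\ff+N$, and $\pi$ is \'etale over $x$. Given one, put $N'=N+x$ and $\ff'=\ff+N'$.

Let $G=\coprod_j G^j$ be the generalized Picard scheme of pairs $\bL=(L,\beta)$, where $L$ is a line bundle of degree $j$ on $C$ and $\beta$ trivializes $L$ along $\pi^*\ff'$. Its Lie algebra is $H^1(D,\cA(-\ff'))$. The \emph{twist} $\Lambda_\bL\subset\pi_*L$ is the preimage of $\Lambda/\cA(-\ff')$ under $\beta$. Since $\cA(-\ff')\subset\Lambda(-N')$, there is a canonical isomorphism
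\begin{equation}\label{can}
\Lambda_\bL|_{N'}\simeq\Lambda|_{N'} .
\end{equation}
In particular, each $\sigma\in\Sigma$ gives a bundle $\sigma_\bL$ of level $N$.

Let $z=(E,\alpha)$ be a bundle of level $N$. An $F$-algebra embedding $\iota$ of $K$ into the generic fiber of $\End E$ defines a line bundle $L=\iota(\cA)E$ on $C$. Let $X_z(k)$ be the set of those $\iota$ for which $(E\subset\pi_*L,\alpha)$ equals $\sigma_{(L,\beta)}$ for some $\beta$ and some $\sigma\in\Sigma(k)$. For a hyperplane $\lambda\subset E|_x$, let $X_{z,\lambda}(k)$ be the subset where $\lambda$ is the kernel of $E|_x\to L|_y$. The sets $X_z(k_r)$ and $X_{z,\lambda}(k_r)$ are defined in the same way after extending scalars.

The \emph{counting measure} of the family is
\[
\nu(f)=\sum_zf(z)\,\frac{\#X_z(k)}{\#\Aut z}.
\]
The choices of $\beta$ form a torsor under $R'(k)$, where $R'=(\cA/\cA(-\ff'))^\times$. Therefore
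\begin{equation}\label{nu}
\nu(f)=\frac1{\#R'(k)}\sum_{\substack{\bL\in G(k),\ \sigma\in\Sigma(k)\\0\le\deg\sigma_\bL<n}}f(\sigma_\bL),
\qquad
\nu(1)=\frac{n\,\#J(k)\,\#\Sigma(k)}{q-1}.
\end{equation}
Twisting by a framed line bundle of degree one on $D$ preserves $f$ and shifts degrees by $n$. So the range of degrees in \eqref{nu} may be replaced by any $n$ consecutive integers. Hence \emph{the sum is unchanged when $f(\sigma_\bL)$ is replaced by $f(\sigma_{\bL\otimes\bL_0})$, for any $\bL_0\in G(k)$.}

This has two consequences. Taking $L_0=\cO_C(-y)$, with its canonical trivialization along $\pi^*(\ff+N)$, we get
\begin{equation}\label{shift}
\nu(f)=\sum_z\sum_\lambda f(z_\lambda)\,\frac{\#X_{z,\lambda}(k)}{\#\Aut z}.
\end{equation}
Next, twisting by $\bL_0$ multiplies the determinant by the norm of $\bL_0$. By class field theory,
\begin{equation}\label{char}
\nu(\chi\circ\det)=0\quad\text{unless $K$ contains the class field of $\chi$.}
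\end{equation}

For $\Lambda\in S(\kb)$, let $\cB_\Lambda\subset\cA_{\kb}$ be the sheaf of elements of $\kb K$ that preserve $\Lambda$. Put
\[
h(\Lambda)=\min\{1-\chi(\cB_\Lambda\cap K')\ :\ K'\text{ a field with }\kb F\subsetneq K'\subset\kb K\}.
\]

\begin{defi}\label{regular} Let $\kappa\ge1$. A family of size $g$ is called:
\begin{enumerate}
\item \emph{$\kappa$-regular} if $h(\Lambda)\ge g/\kappa$ outside a closed subset $S'\subset S_{\kb}$ which is either empty or satisfies $g_C+\dim S'\le g-g/\kappa$;
\item \emph{$\kappa$-presented} if the following holds whenever $z$ and $\lambda$ are defined over $k$, $\spr E\le g$ and $\deg x\le g$. There are affine schemes $V_z,V_{z,\lambda}$, each given by at most $\kappa g$ equations of degree at most $\kappa$ in at most $\kappa g$ variables, and a smooth connected commutative group $U$ of dimension at most $\kappa g$, such that for all $r$
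\[
\#V_z(k_r)=\#U(k_r)\,\#X_z(k_r),\qquad\#V_{z,\lambda}(k_r)=\#U(k_r)\,\#X_{z,\lambda}(k_r).
\]
\end{enumerate}
\end{defi}

The following observation will be used to check regularity. Suppose that $h(\Lambda)<t$. Let $K'$ realize the minimum, and let $\cA'=\cA_{\kb}\cap K'$. Then the genus of $K'$ and the length of $\cA'/(\cB_\Lambda\cap K')$ are both less than $t$. So there is a divisor $\mathfrak e$ of degree less than $t$, supported on $\ff$, such that
\begin{equation}\label{squeeze}
\Lambda'(-\mathfrak e)\subset\Lambda\subset\Lambda',\qquad\text{where }\Lambda'=\cA'\Lambda .
\end{equation}
There are finitely many choices of $K'$ and $\mathfrak e$. For a given $\Lambda'$, the lattices $\Lambda$ in \eqref{squeeze} have colength at most $nt$ in $\Lambda'$, so they form a set of dimension at most $n^2t$.

\subsection{Hitchin fibers}\label{hitchin}

In the situation of Theorem A, let $C$ be the normalization of $C_a$. Let $\theta\in H^0(\cA\otimes\cL)$ be the tautological root of $a$, and let $\cB\subset\cA$ be the direct image of $\cO_{C_a}$. Let $\ff$ be the divisor of the torsion sheaf $\cA/\cB$. Then $\deg\ff=g-g_C$ and $\cA(-\ff)\subset\cB$.

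Let $S$ consist of the $\cB$-stable lattices. Let $\Sigma$ consist of the pairs $(\Lambda,\alpha)$ with $\Lambda\in S$, $\cA\Lambda=\cA$ and $\alpha\theta|_N\alpha^{-1}=\theta_0$. A section of $\End E\otimes\cL$ with characteristic polynomial $a$ is the same as a $\cB$-module structure on $E$. For such a structure $\pi_*L(-\ff)\subset E$. Hence
\[
\#X_z(k)=r_a(z).
\]

\begin{pr}\label{hitreg}
There is $\kappa=\kappa(n)$ such that, if $\ell/(1+\gamma+\deg N)$ is large in terms of $n$, this is a $\kappa$-regular, $\kappa$-presented family of size $g$.
\end{pr}

\begin{proof}
The compactified Jacobian of an integral curve on a smooth surface has dimension equal to the arithmetic genus, in any characteristic \cite{AIK}. Consider the pairs consisting of $L\in J$ and a $\cB$-module $E$ between $\pi_*L(-\ff)$ and $\pi_*L$. They form a variety of dimension $g_C+\dim S$. It maps to compactified Jacobians of $C_a$ with finite fibers, because $\cA E\subset\pi_*L\subset\cA E(\ff)$. Hence $g_C+\dim S\le g$.

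Let $t=g/\kappa$, suppose that $h(\Lambda)<t$, and take $K',\Lambda'$ as in \eqref{squeeze}. Put $m=[\kb K:K']\le n/2$. The lattice $\Lambda'$ is stable under $\cA'$ and $\theta$. So it is a module on the spectral curve of $\theta$ over the smooth model of $K'$. That spectral curve is integral, has degree $m$ over its base, and lies in a line bundle of degree $n\ell/m$. Its arithmetic genus is
\[
g'=1+m(g_{K'}-1)+n(m-1)\ell/2\le g-n^2\ell/4+O(t+1).
\]
By the first paragraph applied to this curve, the possible $\Lambda'$ form a set of dimension at most $g'-g_C$. Let $S'$ be the closure of $\{h<t\}$. Since $g\le n^2\ell$, we obtain
\[
g_C+\dim S'\le g-g/4+O(t+1).
\]
This is at most $g-g/\kappa$ when $\kappa$ is large and $g\ge\kappa$.

For the presentation take $U=1$, and let $V_z\subset H^0(\End E\otimes\cL)$ be the scheme of solutions counted by $r_a(z)$. It has $O(g)$ variables and $O(g)$ equations of degree at most $n$. The subscheme $V_{z,\lambda}$ is cut out by the linear conditions that the endomorphism preserve $\lambda$ and act on $E|_x/\lambda$ by $\theta(y)$.
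\end{proof}

\subsection{Toral sets}\label{toral}

In the situation of Theorem B, identify $F^n$ with $K$. Then $\mathbf g$ defines a vector bundle $\Lambda_0\subset K$ with a framing $\alpha_0$ along $N$. Its multiplier order is $\cB$. After multiplying $\mathbf g$ by an idele of $K$, we may assume that $\cA\Lambda_0=\cA$. Let $\ff$ be the divisor of $\cA/\cB$. Then $\cA(-\ff)=\cA(-\ff)\Lambda_0\subset\Lambda_0$, so $\Lambda_0$ is a lattice.

Let $\Sigma$ be the $R$-orbit of $(\Lambda_0,\alpha_0)$, and let $S$ be the closure of the $R$-orbit of $\Lambda_0$. The stabilizer of $\Lambda_0$ consists of the units of $\cB$. That of $(\Lambda_0,\alpha_0)$ consists of the units in $1+\cB(-N)$. Both are open in affine spaces, hence smooth and connected. Thus $\dim S=g-g_C$, and by Lang's theorem each $\Sigma(k_r)$ is a single $R(k_r)$-orbit.

The group $G(k)$ is a quotient of the idele class group of $K$. So \eqref{nu} and Fact \ref{betti}(3) give
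\begin{equation}\label{toralmass}
\nu(f)=\nu(1)\,\mu_{K,\mathbf g}(f),\qquad\nu(1)\ge q^{-1}(q/4)^g.
\end{equation}

\begin{pr}\label{torreg}
There is $\kappa=\kappa(n)$ such that, if $g\ge1+\gamma+\deg N$, this is a $\kappa$-regular, $\kappa$-presented family of size $g$.
\end{pr}

\begin{proof}
By primitivity, the only choice in \eqref{squeeze} is $K'=\kb K$. So $h(\Lambda)<t$ implies that $g_C<t$ and that $\Lambda'$ is one of finitely many ideals of $\cA_{\kb}$. Hence $g_C+\dim S'\le(n^2+1)t$ if $S'$ is nonempty. Taking $t=g/\kappa$ with $\kappa\ge n^2+2$ proves regularity.

We have $\mu_{\max}(\cA)\le0$, because separable pullback preserves semistability. Also $\deg\cB\ge-g-n$. So $\cB$ is $g$-bounded. If $\spr E\le g$, the algebra homomorphisms $\iota:\cB\to\End E$ are therefore defined by $O(g)$ equations of degree at most two in $O(g)$ variables.

Put $\mathfrak d=\ff+N$, and use a hat for completion along $\mathfrak d$. A homomorphism $\iota$ lies in $X_z$ exactly when there is a $\cB$-linear isomorphism $\widehat\Lambda_0\to\widehat E$ that respects the framings. Such a map has the form $u\mapsto\iota(u)v$. Here $v\in\widehat E(\ff)$, because $1\in\Lambda_0(\ff)$. Since $\iota(\Lambda_0)\subset\End E(\ff)$, the map modulo $E(-\mathfrak d)$ depends only on $v$ modulo $E(-\ff-\mathfrak d)$.

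Let $V_z$ be the scheme of triples
\[
\iota,\qquad v\in E(\ff)/E(-\ff-\mathfrak d),\qquad w\in\Hom(E|_{\mathfrak d},\Lambda_0|_{\mathfrak d}),
\]
such that $\iota(\widehat\Lambda_0)v\subset\widehat E$, and such that the induced map $\Lambda_0|_{\mathfrak d}\to E|_{\mathfrak d}$ respects the framings and has inverse $w$. These are $O(g)$ equations of degree at most three.

For $\iota\in X_z(k_r)$, the possible $(v,w)$ form a torsor under $U(k_r)$. Here $U$ is the group of units in $1+\widehat\cB(-N)$ modulo $1+\widehat\Lambda_0(-\ff-\mathfrak d)$. It is open in an affine space of dimension $O(g)$. Finally, $V_{z,\lambda}$ is cut out by the linear conditions that the ideal of $y$ in $\cB|_x=\cA|_x$ map $E|_x$ into $\lambda$.
\end{proof}

\section{The differential of the Picard action}

We fix a family of size $g$ and an auxiliary point. This section studies the map $\bL\mapsto\Lambda_\bL$ from $G$ to the stack of bundles, for one lattice $\Lambda$ at a time. The main result is Proposition \ref{martens}, which bounds the locus where its differential degenerates. We first dispose of the very unstable bundles.

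\subsection{The cusp}

The next lemma is a first moment estimate. It plays the role of the bounds for Siegel--Eisenstein series in \cite{ELMV}.

\begin{lm}[No escape of mass]\label{cusp}
Let $\Lambda\in\mathrm{Gr}(k_r)$ and $t\geq0$. The proportion of $\bL\in G^j(k_r)$ with $\spr\Lambda_\bL>t$ is at most $e^{O(g)}q^{r(n-t)}$. In particular, the locus of such $\bL$ has codimension at least $t-n$ in $G^j$.
\end{lm}

\begin{proof}
The second assertion follows from the first by the Lang--Weil estimate. For the first, we may assume $r=1$.

Let $\mu_0$ be the slope of $E=\Lambda_\bL$; it is constant on $G^j$. Choose a line bundle $M$ on $D$ of degree $\lfloor\mu_0+t/n\rfloor+1-\gamma$, trivialized near $\ff$. Then
\[
\chi_0:=\chi(E\otimes M^{-1})\le n-t.
\]
If $\spr E>t$, then $\mu_{\max}(E)>\mu_0+t/n$. By Riemann--Roch for the maximal destabilizing subbundle, $E\otimes M^{-1}$ then has a nonzero section. Viewed as a section of $L\otimes\pi^*M^{-1}$, it has a divisor $Z$ of degree $\delta+\chi_0+g_C-1$, where $\delta=\dim_k\cA/\Lambda$.

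Fix an effective divisor $Z$ of this degree. It determines $L$, and it determines the section up to a scalar. Let $Z_0=\min(Z,\pi^*\ff)$, and let $\mathfrak a\subset\cA/\cA(-\ff)$ be the ideal of $Z_0$. As $\beta$ varies, the image of the section is uniformly distributed among the generators of $\mathfrak a$. The generators form a proportion at least $2^{-n\deg\ff}$ of $\mathfrak a$. The elements of $\mathfrak a$ that lie in $\Lambda/\cA(-\ff)$ form a subspace of codimension at least $\delta-\deg Z_0$. So the section lies in $E\otimes M^{-1}$ with probability at most $2^{n\deg\ff}q^{\deg Z_0-\delta}$.

There are at most $2^{n\deg\ff}$ choices of $Z_0$. For each of them there are at most $2\cdot4^{g_C}q^{\deg Z-\deg Z_0}$ choices of $Z$. Summing, and dividing by $\#J(k)\ge(q/4)^{g_C}$, gives the bound $e^{O(g)}q^{\chi_0}$.
\end{proof}

\subsection{The degeneracy locus}

We now work over $\kb$. In this subsection $F$ and $K$ denote the function fields over $\kb$.

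For $E=\Lambda_\bL$, the field $K$ acts on the generic fiber of $E$ through an embedding $\iota$. A rational section $\varphi$ of $\End E\otimes\omega_D$ defines the $F$-linear functional
\[
\tau_\varphi:K\to\Omega^1_F,\qquad u\mapsto\tr(\iota(u)\varphi).
\]
By Serre duality, $\varphi\mapsto\tau_\varphi$ induces the transpose of the map
\[
H^1(\cA(-\ff'))\to H^1(\End E(-N')).
\]
This map is the differential of $\bL\mapsto\Lambda_\bL$, when the bundle is framed along $N'$ by \eqref{can}.

\begin{pr}\label{martens}
There is $B_1=B_1(n)\geq1$ with the following property. Let $t\ge1+\gamma+\deg N'$ be an integer. Let $\Omega\subset\Hom_F(K,\Omega^1_F)$ be a $\kb$-subspace of dimension at most $t$, and let $h(\Lambda)\ge B_1t$. Consider the set of $\bL\in G^j$ for which some non-scalar
\[
\varphi\in H^0(\End\Lambda_\bL\otimes\omega_D(N'))
\]
satisfies $\tau_\varphi\in\Omega$. This set has codimension at least $t$.
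\end{pr}

\begin{proof}
By Lemma \ref{cusp} we need only consider $\bL$ for which $E=\Lambda_\bL$ satisfies $\spr E\le t+n$. Let $\varphi_0$ be a section as in the statement. Fix a point $\infty\in D$.

\emph{Step 1: a gap in the slopes.} The order $\cB=\cB_\Lambda$ equals $K\cap\End E$, so it is a subbundle of $\End E$. Let $\cN=\End E/\cB$. Let $\fm=\cB^\perp\subset\End E$ be the orthogonal for the trace form, so that $\fm=\cN^\vee$.

Put $t_i=\rho^it$, where $\rho=\rho(n)$ is a large integer. Since $\fm$ has rank less than $n^2$, there is $0\le i<n^2$ such that $\fm$ has no Harder--Narasimhan slope in $[-t_{i+1},-t_i)$. Let $\fm_1\subset\fm$ be the step with slopes at least $-t_i$, and let $V$ be its generic fiber. The subbundle
\[
\cN'=(\fm/\fm_1)^\vee\subset\cN
\]
has all slopes greater than $t_{i+1}$, and its generic fiber is $V^\perp/K$. Choose a basis $\varphi_1,\dots,\varphi_m$ of $V$ in $H^0(\fm_1((t_i+2\gamma)\infty))$.

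Consider the $F$-linear map defined on the generic fiber of $\cN$ by
\[
\psi(\xi)=\bigl(u\mapsto\tr([\xi,\iota(u)]\varphi_p)\bigr)_{0\le p\le m}.
\]

\emph{Step 2: $\psi$ is nonzero on $\cN'$.} Suppose that it vanishes there. Since $\tr([\xi,u]\varphi)=\tr(\xi[u,\varphi])$, we get $[K,V]\subset V$ and $[K,\varphi_0]\subset V\otimes\Omega^1_F$. We construct a proper saturated $t_i$-bounded subalgebra $\cR\subset\End E$ that contains $\cB$.

If $V=0$, take for $\cR$ the centralizer of $\varphi_0$. It is proper because $\varphi_0$ is not scalar.

Suppose that $V\ne0$. Over an algebraic closure of $F$, the algebra $K$ becomes the diagonal matrices and $K^\perp$ the matrices with zero diagonal. The characteristic is odd, so the functionals $u\mapsto u_a-u_b$, for $a\neq b$, are pairwise distinct. Hence $[K,V]\subset V$ forces $V$ to be spanned by matrix units. It follows that $KV\subset V$. Take
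\[
\cR=\ker\bigl(\End E\to\mathcal Hom(\fm_1,\End E/\fm_1)\bigr),
\]
where the map is given by left multiplication. This subalgebra is proper: the trace vanishes on $V$, but it does not vanish on any nonzero left ideal.

In both cases $\cR$ is $t_i$-bounded by Fact \ref{bounded}. So is its commutant
\[
\mathcal Z=\ker\bigl(\End E\to\mathcal Hom(\cR,\End E)\bigr).
\]
The generic fiber of $\cR$ contains $K$, so it acts irreducibly, and its commutant is a subfield $K'\subset K$. By the density theorem $K'\ne F$. Since $\mathcal Z=\cB\cap K'$, we get
\[
h(\Lambda)\le1-\chi(\mathcal Z)=O(t_i)=O(\rho^{n^2}t).
\]
This is a contradiction if $B_1$ is large in terms of $n$ and $\rho$.

\emph{Step 3: the dimension count.} Fix $i$ and $m$. By Fact \ref{bounded}, the tuple $(E,\varphi_0,\dots,\varphi_m,\tau)$, where $\tau=\tau_{\varphi_0}\in\Omega$, varies in a family of dimension $O(t_i)$.

For a fixed tuple, let $W$ be the scheme of pairs $(\bL,\ \Lambda_\bL\simeq E)$. Its Zariski tangent space at our point is $H^0(\End E/\cA(-\ff'))$, whose dimension is at most
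\[
h^0(\End E)+h^1(\cA(-\ff'))=\dim G+O(t).
\]
This space surjects onto $H^0(\cN)$, because $\cB/\cA(-\ff')$ is torsion. A tangent vector with image $\xi$ changes $\iota$ by $\pm[\xi,\iota]$.

Let $W'\subset W$ be defined by $\tau_{\varphi_0}=\tau$ and by $\tr(\iota(K)\varphi_p)=0$ for $p\ge1$. The codimension of its tangent space in that of $W$ is the rank of $\psi$ on $H^0(\cN)$.

Put $e=t_{i+1}-2\gamma$. The bundle $\cN'(-e\infty)$ is globally generated, so by Step 2 it has a section $\xi$ with $\psi(\xi)\ne0$. Multiplying $\xi$ by $H^0(\cO_D(e\infty))$ shows that the rank of $\psi$ is at least $t_{i+1}-3\gamma$.

So $W'$ has local dimension at most $\dim G-t_{i+1}+O(t)$ at every point obtained from Step 1. Letting the tuple vary, the corresponding $\bL$ form a set of dimension at most $\dim G-t_{i+1}+O(t_i)$. The implied constant does not depend on $\rho$. For $\rho$ large, the dimension is at most $\dim G-t$.
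\end{proof}

\section{The top cohomology along a pencil of hyperplanes}

We now show that $\#X_{z,\lambda}(k)$ is almost independent of $\lambda$. The family is assumed to be $\kappa$-regular and $\kappa$-presented, with $\kappa=\kappa(n)$ large enough for Propositions \ref{hitreg} and \ref{torreg}. Let $s\ge1+\gamma+\deg N$ be an integer, and fix an auxiliary point with $\deg x\le2s\le g$.

\subsection{Vanishing cycles with small support}

The following lemma is a variant of the argument in Katz's appendix to \cite{HK}.

\begin{lm}\label{pencil}
Let $Y$ be proper over $k_r$, of dimension at most $d$, and let $Z\subset Y_{\kb}$ be closed of dimension at most $d-c$. Let $p:I\to Y\times\PP^1$ be separated and of finite type, with fibers of dimension at most $e$. Assume that $\cK=Rp_!\mathbb Q_l$ is locally acyclic over $\PP^1$ outside $Z\times\PP^1$. Then, for $v,v'\in\PP^1(k_r)$,
\[
|\#I_v(k_r)-\#I_{v'}(k_r)|\le(b(I_v)+b(I_{v'}))\,q^{r(d-c/2+e+1)}.
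\]
\end{lm}

\begin{proof}
On each geometric fiber over $\PP^1$, the complex $\cK$ lies in degrees at most $2e$. It therefore lies in ${}^pD^{\le d+2e}$. Nearby cycles are right exact for the perverse $t$-structure \cite[\S4.4]{BBD}. So the vanishing cycles at any point of $\PP^1$ also lie in ${}^pD^{\le d+2e}$. They are supported on $Z$, so their hypercohomology vanishes above degree $(d+2e)+(d-c)$.

Since $Y$ is proper, all specialization maps of $R^i\mathrm{pr}_{2*}\cK$ are isomorphisms for $i\ge2d-c+2e+2$. These sheaves are therefore lisse on $\PP^1$, and hence geometrically constant. Their Frobenius traces at $v$ and $v'$ agree. The stalk at $v$ is $H^i_c(I_{v,\kb},\mathbb Q_l)$. Deligne's bound \cite{De2} for the remaining degrees gives the result.
\end{proof}

\subsection{Proper families and local acyclicity}

Let $P=G/R$ be the scheme of line bundles on $C$ trivialized along $\pi^*x$. Its identity component is an extension of $J$ by a torus of dimension $n\deg x-1$. Over $\kb$ the extension is classified by finitely many points of the dual abelian variety. These points are torsion, because $k$ is finite. So $P^0$ is isogenous over $\kb$ to the product of $J$ and the torus. Its largest abelian subvariety $A$ is defined over $k$ and has dimension $g_C$.

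Form the contracted products
\[
\YY=G\times^RS,\qquad\YY_\Sigma=G\times^R\Sigma .
\]
A point $u\in\YY$ consists of a point of $P$ and a subsheaf $E_u\subset\pi_*L$. It comes with an identification $E_u|_x=\cA|_x$. A point of $\YY_\Sigma$ also carries a framing $\alpha_u$ along $N$. The group $G$ acts on both spaces. The map $\YY\to P$ is projective, since $\YY$ is closed in a relative Quot scheme.

Consider the subgroup of elements of $G$ that map into $A$ and whose norm is trivial as a line bundle on $D$ framed along $N'$. Let $H$ be its reduced identity component. It has codimension $O(s)$ in $G$. Let
\[
\Omega\subset H^1(\cA(-\ff'))^\vee=\Hom(\cA(-\ff'),\omega_D)
\]
be the annihilator of the Lie algebra of $H$. Then $\dim\Omega=O(s)$.

Call $u\in\YY(\kb)$ \emph{good} if every $\varphi\in H^0(\End E_u\otimes\omega_D(N'))$ with $\tau_\varphi\in\Omega_{\kb}$ is scalar. Let $c$ be an integer with
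\begin{equation}\label{crange}
\max(\dim\Omega,\ 3s)\le c\le g/(\kappa B_1).
\end{equation}
Apply Proposition \ref{martens} with $t=c$ to each $\Lambda\notin S'$, and use regularity for $S'$. Over each component of $P$, the points that are not good form a constructible set of dimension at most
\begin{equation}\label{bad}
\dim P+\max(\dim S-c,\ \dim S')\le g-c+O(s).
\end{equation}

Let $\Pi\simeq\operatorname{Res}_{k(x)/k}\PP^{n-1}$ be the variety of hyperplanes in $\cA|_x$. Fix $z=(E,\alpha)$ and a hyperplane $\lambda\subset E|_x$. Let $I\to\YY\times\Pi$ be the scheme of triples
\[
u\in\YY_\Sigma,\qquad v\in\Pi,\qquad(E_u,\alpha_u,v)\xrightarrow{\ \sim\ }(E,\alpha,\lambda).
\]

\begin{lm}\label{acyclic}
Let $Y\subset\YY$ be the preimage of a coset of $A$, and let $\PP^1\to\Pi$ be a morphism. Let $p$ be the base change of $I\to\YY\times\Pi$ to $Y\times\PP^1$. Then $Rp_!\mathbb Q_l$ is locally acyclic over $\PP^1$ near $\{u\}\times\PP^1$, for every good $u\in Y$.
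\end{lm}

\begin{proof}
Let $\mathfrak M$ be the stack, smooth over $Y$, whose fiber $\mathfrak M_u$ classifies the following data:
\begin{itemize}
\item a bundle $E'$ of rank $n$, with an isomorphism $E'|_N\simeq E_u|_N$;
\item an isomorphism $\det E'\simeq\det E_u$, compatible with the first along $N$;
\item a hyperplane in $E'|_x$.
\end{itemize}
The group $H$ preserves $Y$. For $\eta\in H$, the isomorphism \eqref{can} identifies $E_{\eta u}$ with $E_u$ along $N'$. The norm of $\eta$ is trivial, so there is also a compatible isomorphism of determinants. We obtain a morphism over $Y\times\PP^1$,
\[
\Psi:H\times Y\times\PP^1\to\mathfrak M\times\PP^1,\qquad(\eta,u,v)\mapsto((u,E_{\eta u},v),v).
\]

We claim that $\Psi$ is smooth at $(1,u,v)$ if $u$ is good. Both sides are smooth over $Y\times\PP^1$, so it suffices to check the map $H\to\mathfrak M_u$.

This map factors through the smooth stack $\mathfrak N_u$ of bundles identified with $E_u$ along $N'$, with a compatible isomorphism of determinants. The map $\mathfrak N_u\to\mathfrak M_u$ defined by $v$ is smooth, because $\mathrm{SL}_n\to\PP^{n-1}$ is smooth. The tangent space of $\mathfrak N_u$ is the kernel of the trace on $H^1(\End E_u(-N'))$. By Serre duality, this kernel is the annihilator of the scalar sections $\varphi$. Since $u$ is good, only scalar sections annihilate the image of the Lie algebra of $H$. So $H\to\mathfrak N_u$ is smooth at $1$, and the claim follows.

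Let $I_{\mathfrak M}\to\mathfrak M$ parametrize a lift of $u$ to $\YY_\Sigma$, together with an isomorphism from $E'$, with its induced framing and its hyperplane, to $(E,\alpha,\lambda)$. Since $H$ acts on $\YY_\Sigma$, the pullback of $I$ under
\[
\mathrm{act}:H\times Y\times\PP^1\to Y\times\PP^1
\]
equals the pullback of $I_{\mathfrak M}\times\PP^1$ under $\Psi$. By base change, $\mathrm{act}^*Rp_!\mathbb Q_l$ is the pullback under $\Psi$ of a complex that comes from $\mathfrak M$.

A complex pulled back from the first factor of a product over a field is locally acyclic over the second factor \cite[2.16]{De1}. Local acyclicity is local for the smooth topology. The morphism $\mathrm{act}$ is smooth, and $\Psi$ is smooth at $(1,u,v)$. The lemma follows.
\end{proof}

\subsection{The comparison}

\begin{pr}[Equidistribution of the hyperplane]\label{compare}
Let $s\le t\le g$, and let $z,\lambda$ be defined over $k$, with $\spr E\le t$. Then
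\begin{equation}\label{upper}
\#X_z(k)\le e^{O(g)}q^{g+O(t)}.
\end{equation}
If $c$ satisfies \eqref{crange}, then also
\begin{equation}\label{equi}
\bigl|\#X_z(k)-\#\Pi(k)\,\#X_{z,\lambda}(k)\bigr|\le e^{O(g)}q^{g-c/2+O(t)}.
\end{equation}
\end{pr}

\begin{proof}
In this proof, $\ll$ denotes a bound whose constant may depend on all the data but not on $r$.

Let $T_x=(\cA|_x)^\times$, viewed as a torus over $k$. A $k_r$-point of $\YY_\Sigma$ with an isomorphism to $z$ amounts to an element of $X_z(k_r)$ and a trivialization of $L$ along $\pi^*x$. It determines the hyperplane $v\in\Pi(k_r)$ that corresponds to $\lambda$. Let $v_0\in\Pi(k)$ be the ideal of $y$. For any trivialization, $v_0$ corresponds to the kernel of $E_u|_x\to L|_y$. Therefore
\begin{equation}\label{two}
\begin{aligned}
\sum_{v\in\Pi(k_r)}\#I_v(k_r)&=\#T_x(k_r)\,\#X_z(k_r),\\
\#I_{v_0}(k_r)&=\#T_x(k_r)\,\#X_{z,\lambda}(k_r).
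\end{aligned}
\end{equation}

Only finitely many components of $P$ meet the image of $I$. Their $k_r$-points form $\ll q^{rn\deg x}$ cosets of $A(k_r)$. The preimage $Y$ of a coset of $A$ is proper, of dimension $g_C+\dim S\le g$. The fibers of $I\to\YY\times\Pi$ have dimension at most $n^2\deg N+h^0(\End E)=O(t)$.

Any $v\in\Pi(k_r)$ is joined to $v_0$ by a morphism $\PP^1\to\Pi$ over $k_r$. By Lemma \ref{acyclic} and \eqref{bad}, we may apply Lemma \ref{pencil} over each coset. By constructibility, the Betti numbers that occur are bounded independently of $r$, of $v$ and of the coset. Summing over cosets gives
\[
|\#I_v(k_r)-\#I_{v_0}(k_r)|\ll q^{r(g-c/2+O(t))}.
\]
Now sum over $v$, use \eqref{two}, and multiply by $\#U(k_r)$. We get
\[
|\#V_z(k_r)-\#(\Pi\times V_{z,\lambda})(k_r)|\ll q^{r(\dim U+g-c/2+O(t))}.
\]
By Fact \ref{betti}(1), and since $b(\Pi)=n^{\deg x}$, both schemes have total Betti number $e^{O(g)}$. Fact \ref{betti}(2) therefore gives the same bound for $r=1$, with constant $e^{O(g)}$. Dividing by $\#U(k)\ge(q/4)^{\dim U}$ proves \eqref{equi}.

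Finally, $\dim I\le g+O(t)$, so \eqref{two} gives $\#X_z(k_r)\ll q^{r(g+O(t))}$. The same argument, with $V'$ empty in Fact \ref{betti}(2), proves \eqref{upper}.
\end{proof}

\section{Proofs of Theorems A and B}

We first combine Proposition \ref{compare} with the spectral gap. The two main theorems then follow by applying the result to the families of \S\ref{hitchin} and \S\ref{toral}.

\subsection{Equidistribution of regular families}

\begin{tm}\label{main}
There are $B_0,q_0$, depending only on $n$, with the following property. Let $q\ge q_0$ be odd. Consider a $\kappa$-regular, $\kappa$-presented family of size $g\ge B_0(1+\gamma+\deg N)$. Then every test function $f\in L^2_0$ of level $N$ satisfies
\[
|\nu(f)|\le q^{\,g-g/B_0}\|f\|_\infty .
\]
\end{tm}

\begin{proof}
Put $s=\lfloor g/B_0\rfloor$. Then $s\ge1+\gamma+\deg N$ and $B_0s\le g\le2B_0s$. The constants $b_1,b_2,m$ below depend only on $n$. We choose $B_0$ after them, and $q_0$ last. In particular, each factor $e^{O(g)}$ in Lemma \ref{cusp} and Proposition \ref{compare} is at most $q^s$.

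\emph{The auxiliary point.} Choose a prime $d$ with $s<d\le2s$. The curve $C$ has at least $q^d-2gq^{d/2}$ points over $k_d$. Of these, $O(gq)$ lie over $D(k)$, over $\ff+N$, or over a branch point. Since $g\le2B_0d$ and $q\geq q_0$, some point remains. It defines an auxiliary point with $\deg x=d$.

\emph{The total mass.} By Lemma \ref{cusp} and \eqref{nu}, for every $t\geq0$,
\begin{equation}\label{tail}
\nu(\spr E>t)\le q^{s+n-t}\,\nu(1).
\end{equation}
So at least half of the mass lies on bundles with $\spr E\le n+2s$. By Fact \ref{bounded}(2) there are $q^{O(s)}$ such $z$. Hence \eqref{upper} gives $\nu(1)\le q^{g+b_1s}$ for some integer $b_1\geq0$.

From now on let $t=(b_1+n+4)s$. Then \eqref{tail} gives $\nu(\spr E>t)\le q^{g-3s}$.

\emph{Almost invariance.} Let $f'$ be any test function of level $N$ with $\|f'\|_\infty\le1$. By \eqref{shift},
\[
\nu(f')-\nu(\mathsf Tf')=\sum_z\sum_\lambda\frac{f'(z_\lambda)}{\#\Aut z}\Bigl(\#X_{z,\lambda}(k)-\frac{\#X_z(k)}{\#\Pi(k)}\Bigr).
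\]
The terms with $\spr E>t$ contribute at most $2q^{g-3s}$. There are $q^{O(s)}$ other pairs $(z,\lambda)$. By \eqref{equi} they contribute at most $q^{g-c/2+O(s)}$.

Take $c=b_2s$, with $b_2$ so large that the last bound is at most $q^{g-3s}$ and the first inequality in \eqref{crange} holds. Take $B_0$ so large that $\max(t,2s)\le g$ and the second inequality in \eqref{crange} holds. Then
\begin{equation}\label{inv}
|\nu(f')-\nu(\mathsf Tf')|\le3q^{g-3s}.
\end{equation}

\emph{Conclusion.} Let $f\in L^2_0$ with $\|f\|_\infty\le1$. By Fact \ref{gap}, $\|\mathsf T^mf\|_2\le q^{-ms/4}$. If $\spr E\le t$, then \eqref{haar} gives
\[
|\mathsf T^mf(z)|^2\le m_N\,\#\Aut z\;\|\mathsf T^mf\|_2^2\le q^{O(s)-ms/2}.
\]
Choose $m$ so that $|\mathsf T^mf(z)|\le q^{-(b_1+3)s}$ for these $z$. Then $|\nu(\mathsf T^mf)|\le2q^{g-3s}$.

The operator $\mathsf T$ does not increase the supremum norm. Applying \eqref{inv} to $f,\mathsf Tf,\dots,\mathsf T^{m-1}f$, we obtain
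\[
|\nu(f)|\le(3m+2)\,q^{g-3s}\le q^{g-2s}\le q^{g-g/B_0}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem A}

We use the family of \S\ref{hitchin}. For $B$ large we have $g\ge\ell/2$, and Proposition \ref{hitreg} and Theorem \ref{main} apply.

Let $[z]$ be the class of $z$ under twisting by framed line bundles. The function $r_a$ is constant on $[z]$. Put
\[
m[z]=\sum_{z''\in[z]}\frac1{\#\Aut z''},\qquad f_z=\frac{\mathbf 1_{[z]}}{m[z]},
\]
where the sum is again over degrees in $[0,n)$. Then
\[
\nu(f_z)=r_a(z),\qquad\mu(f_z\cdot\chi\circ\det)=\frac{\chi(\det z)}{m_N},\qquad\|f_z\|_\infty\le q^{O(1+\gamma+\spr E)}.
\]

If $z$ and $z'$ have the same framed determinant, then $f_z-f_{z'}\in L^2_0$. Theorem \ref{main} gives
\[
|r_a(z)-r_a(z')|\le q^{\,g-g/B_0+O(1+\gamma+\spr E+\spr E')}.
\]
For $B$ large, this proves (1).

For (2), decompose $f_E=f_0+f_1$. By \eqref{char} and the hypothesis on $k(C_a)$, only the trivial character contributes to $\nu(f_1)$. Hence $\nu(f_1)=\nu(1)/m_0$, and
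\[
|r_a(E)-\nu(1)/m_0|=|\nu(f_0)|\le q^{\,g-g/B_0+O(1+\gamma+\spr E)}.
\]
The pairs $(E,\theta)$ are the torsion-free sheaves of rank one on $C_a$. Each has automorphism group $k^\times$, and by \eqref{nu} their number is the same in each degree. Thus
\[
\nu(1)=\frac{n\,\#\overline J_a(k)}{q-1},
\]
and $\nu(1)/m_0$ is the stated main term.

Since $\overline J_a$ contains $\Pic^0(C_a)$, this main term is at least $(q/4)^gq^{-O(1+\gamma)}$. Enlarge $q_0$ so that $4\le q^{1/(2B_0)}$. The relative error is then at most $q^{-g/(2B_0)+O(1+\gamma+\spr E)}$, which is at most $q^{-\ell/B}$ for $B$ large. \qed

\subsection{Proof of Theorem B}

We use the family of \S\ref{toral} and decompose $f=f_0+f_1$. Let $\chi\neq1$ have conductor at most $N$. By \eqref{char}, $\mu_{K,\mathbf g}(\chi\circ\det)=0$ unless the class field of $\chi$ lies in $K$. By primitivity that class field would be $K$ itself, and in this case $\chi$ does not occur in $f_1$, by hypothesis. Hence $\mu_{K,\mathbf g}(f_1)=\mu(f)$.

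By Proposition \ref{torreg}, Theorem \ref{main} and \eqref{toralmass},
\[
|\mu_{K,\mathbf g}(f)-\mu(f)|=\frac{|\nu(f_0)|}{\nu(1)}\le2q\cdot4^g\,q^{-g/B_0}\|f\|_\infty .
\]
For $B$ and $q_0$ large, this is at most $q^{-g/B}\|f\|_\infty$. \qed

\end{document}
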